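# Witt vector cohomology in families and Witt-rationality of F-rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that F-rational singularities over a perfect field are Witt-rational in every dimension. We also prove the uniform Witt Grauert–Riemenschneider theorem in every dimension, and the conjecture of Chatzistamatiou and Rülling that the two definitions of Witt-rationality agree. Resolution of singularities is not assumed. The main tools are a fibrewise vanishing criterion for Witt vector cohomology and a local-to-global map on $W_n$-valued local cohomology.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$. A variety is an integral separated $k$-scheme of finite type.

A *quasi-resolution* $\pi:Y\to X$ is a projective, surjective, generically finite and generically purely inseparable morphism of varieties, where $Y$ is normal and admits a finite surjection from a smooth variety. This agrees with the definition in [CR], as one sees by composing with a power of Frobenius.

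Following Chatzistamatiou and Rülling [CR], $X$ is *Witt-rational* if, for every quasi-resolution, a power of $p$ kills:

- **(W1)** the cohomology sheaves of the cone of $W\mathcal O_X\to R\pi_*W\mathcal O_Y$;
- **(W2)** the sheaves $R^i\pi_*W\omega_Y$ for $i>0$.

Blickle and Esnault [BE] gave an earlier definition. We call $X$ *BE-Witt-rational* if, for some generically étale alteration $g:Y_1\to X$ with $Y_1$ smooth, the map $W\mathcal O_X\otimes\mathbb Q\to Rg_*W\mathcal O_{Y_1}\otimes\mathbb Q$ splits in the derived category of abelian sheaves.

### Previous results

The best results I know of are the following.

1. Smith [Sm] proved that F-rational singularities are pseudo-rational. Baudin [Ba] proved that they are $\mathbb Q_p$-rational, a condition on the slope $0$ part only. He proved Witt-rationality, which concerns all slopes in $[0,1)$, in dimension $3$. His results also cover quasi-F-rational singularities.
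2. For $\pi:Y\to X$ proper and birational with $Y$ smooth, Baudin [Ba, Theorem A] proved that $R^i\pi_*W\omega_Y$ is bounded torsion for $i>0$. He reserves the name *Witt–GR vanishing* for the stronger statement that one power of $p$ kills $R^i\pi_*W_n\omega_Y$ for all $n$. He proved this when $\dim Y\le3$, and when $X$ is projective with isolated singularities. Removing these restrictions is raised in the introduction of [BKR].
3. Chatzistamatiou and Rülling proved that Witt-rational implies BE-Witt-rational, and conjectured the converse [CR, Introduction]. Baudin proved a $\mathbb Q_p$-version of such a splitting criterion.

### New results

For a variety $X$ of dimension $d$ and an integer $h\ge1$, consider the following condition.

$(*_h)$ Let $x\in X$ be closed, $0\ne c\in\mathcal O_{X,x}$, and $\xi\in H^d_x(W_h\mathcal O_X)$. If $[c]F^a\xi=0$ for all $a\ge0$, then $\xi$ maps to $0$ in $H^d_x(\mathcal O_X)$.

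F-rational varieties are normal and Cohen–Macaulay, and satisfy $(*_1)$. The $h$-quasi-F-rational varieties of [K+] satisfy $(*_h)$.

**Theorem A.** *A normal Cohen–Macaulay variety satisfying $(*_h)$ for some $h$ is Witt-rational. In particular, every F-rational variety is Witt-rational.*

**Theorem B.** *Let $\pi:Y\to X$ be a proper surjective morphism of varieties, with $Y$ smooth. There is an integer $e$ such that*
$$p^eR^j\pi_*W_n\omega_Y=0\qquad\text{for all }n\ge1\text{ and all }j>\dim Y-\dim X.$$

Write $H^i_c(-)^{<1}$ for the part of slope $<1$ of compactly supported rigid cohomology.

**Theorem C.** *For a variety $X$, the following are equivalent.*

1. *$X$ is Witt-rational.*
2. *$X$ is BE-Witt-rational.*
3. *For one (equivalently, every) quasi-resolution $Y\to X$, each closed fibre $Y_x$ is geometrically connected and satisfies $H^i_c(Y_x)^{<1}=0$ for $i>0$.*

These theorems rest on the following criterion. It needs no flatness or smoothness. Put $W_\infty=W$.

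**Theorem D.** *Let $f:\overline Y\to X$ be a projective morphism of $k$-schemes of finite type. Let $\mathcal I\subset\mathcal O_{\overline Y}$ be a coherent ideal, and put $Y=\overline Y\setminus V(\mathcal I)$. For each fixed $i$, the following are equivalent.*

1. *$H^i_c(Y_x)^{<1}=0$ for every closed point $x\in X$.*
2. *One power of $p$ kills $R^if_*W_n\mathcal I$ for all $1\le n\le\infty$.*
3. *$R^if_*W\mathcal I\otimes\mathbb Q=0$.*

**Corollary E.** *Let $X'\to X$ be a proper birational morphism of Witt-rational varieties over $\mathbb F_q$, for example of F-rational varieties. Then $\#X'_x(\mathbb F_q)\equiv1\pmod q$ for every $x\in X(\mathbb F_q)$.*

We do not settle whether all klt or all pseudo-rational singularities are Witt-rational.

### Method

The starting point is Matsumoto's work on heights of K3 surfaces [Ma, §6.1]. He maps $W_n$-valued local cohomology at a singular point to global Witt vector cohomology, and reads off a map from the first $V$-adic layer on which it is nonzero. We use both devices.

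In §5 we show that the local-to-global map is injective in low degrees, up to a power of $p$ that depends neither on $n$ nor on the point. Global vanishing then gives local vanishing. In §6 we examine Frobenius on the first nonzero layer of a local class.

Uniformity in $n$ is the main difficulty. We obtain it by representing relative Witt vector cohomology, for all $n$ at once, by a single bounded complex of formal groups.

## 2. Conventions and quoted results

A family of groups or sheaves is *negligible* if one power of $p$ kills all its members. A family of maps is an *isogeny* if its kernels and cokernels are negligible. For maps of complexes, we require that the cones have negligible cohomology. Our complexes have amplitude bounded independently of the indices. Negligibility therefore passes through the long exact sequences and spectral sequences used below.

We use the following results.

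**(Q1)** [BBE, Theorem 1.1 and §2]. If $\overline Y$ is proper over $k$ and $Y=\overline Y\setminus V(\mathcal I)$, then $H^i(\overline Y,W\mathcal I)\otimes\mathbb Q\cong H^i_c(Y)^{<1}$. These groups have the usual long exact sequence for an open subset and its complement.

**(Q2)** [dJ], [CR, Theorem 2]. Every variety has a generically étale alteration by a smooth quasi-projective variety, and has a quasi-resolution. Condition (W1) holds when $X$ is normal and finitely covered by a smooth variety. Consequently, for any $X$, (W1) for one quasi-resolution implies (W1) for all.

**(Q3)** [Ba, Theorem B and the generalization stated after it]. If $P$ is a smooth proper variety and $D$ is an effective semiample divisor, then $H^i(P,W\mathcal I_D)\otimes\mathbb Q=0$ for $i<\kappa(P,D)$. Only the case of big $D$ is needed for Theorems A and C.

**(Q4)** Duality [Ek]. For finite $n$, let $\omega_n^\bullet$ be the dualizing complex of $W_nX$ over $W_n(k)$, and let $\mathbb D$ be the associated duality functor. If $\pi:Y\to X$ is proper and $Y$ is smooth of dimension $d$, then $W_n\omega_Y=W_n\Omega^d_Y$ and
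$$\mathbb D(R\pi_*W_n\mathcal O_Y)=R\pi_*W_n\omega_Y[d].$$
For a bounded coherent complex $\mathcal K$ and a closed point $x$, the module $H^i_x(\mathcal K)$ is the Matlis dual of $\mathcal H^{-i}(\mathbb D\mathcal K)_x$.

## 3. Complexes of formal groups

Let $R$ be an $\mathbb F_p$-algebra. A *formal group* is a commutative formal group law in finitely many variables. A *morphism* is a tuple of power series without constant terms; it need not be a homomorphism. The components of $[p]_G$ are series in the $p$-th powers of the coordinates.

For a possibly non-unital $R$-algebra $J$, consider the group of curves $G(TJ[[T]])$, with $V\gamma(T)=\gamma(T^p)$. Let $M(G;J)$ be the subgroup of $p$-typical curves. It is the image of Cartier's projector $\varepsilon$, which is functorial in $J$ and commutes with homomorphisms. Put
$$M_n(G;J)=M(G;J)/V^nM(G;J),\qquad M_\infty=M,\qquad V^\infty=0.$$
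We omit $J$ when $J=R$. We use these facts from Cartier theory [Zi].

- The functor $J\mapsto M_n(G;J)$ is exact, because the functor of curves is exact and $V$ is injective. If $J^2=0$, then $p$ kills $M_n(G;J)$.
- For finite $n$, $M_n(G)$ is a $W_n(R)$-module. It has a filtration with quotients $F^j_*\operatorname{Lie}G$ for $0\le j<n$.
- The functor $M$ is an equivalence onto the $V$-complete Cartier modules with $V$ injective and $M/VM$ finite free. It is compatible with base change.

Over a perfect field, the reduced kernel $Z$ and the image $I$ of a homomorphism $G\to H$ are smooth formal subgroups. Quotients by smooth subgroups exist, and the quotient maps are formally smooth. The map $G/Z\to I$ is faithfully flat with finite connected kernel. See [De, Chapter II].

### 3.1. Bounding denominators

In this subsection $R$ is a domain, $K$ is its fraction field, and $L$ is an algebraic closure of $K$. "For sufficiently divisible $t$" means for all nonzero multiples of some fixed nonzero element of $R$.

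For a morphism $f$ over $K$, put $f^{[t]}(x)=t^{-1}f(tx)$. This operation respects composition. If $G$ is a formal group over $R$, so is $G^{[t]}$. The homomorphism $x\mapsto tx$ identifies $M_n(G^{[t]})$ with $M_n(G;tR)$.

Call $f$ *moderate* if $f(cx)$ has coefficients in $R$ for some $0\ne c\in R$. Composites of moderate morphisms are moderate. If $f$ is moderate and its linear part is defined over $R$, then $f^{[t]}$ is defined over $R$ whenever $c^2\mid t$.

A moderate morphism with invertible Jacobian has a moderate inverse. To see this, normalize its linear part to the identity and invert $f^{[t]}$ over $R$.

**Lemma 3.1.** *Let $u_1,\dots,u_m\in R[[x_1,\dots,x_m]]$ have no constant terms, and suppose that $L[[x]]/(u)$ is finite-dimensional. Let $g\in L[[y_1,\dots,y_m]]$ satisfy $g(0)=0$ and $g(u)\in R[[x]]$. Then $g$ has coefficients in $K$ and is moderate.*

*Proof.* Choose $N$ with $(x)^N\subset(u)L[[x]]$. Linear algebra modulo $(x)^{N+1}$ gives $0\ne c\in R$ such that, for every monomial $x^\mu$ of degree $N$,
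$$cx^\mu\equiv\sum_{|\nu|=N}a_{\mu\nu}x^\nu\pmod{(u)R[[x]]},\qquad a_{\mu\nu}\in(x)R[[x]].$$
Put $A=R[[x/c]]$. The matrix $1-(a_{\mu\nu}/c)$ is invertible over $A$. Hence $cx^\mu\in(u)A$ whenever $|\mu|=N$.

Choose monomials $b_1=1,b_2,\dots,b_l$ that form a basis of $L[[x]]/(u)$. Modulo $(u)+(x)^N$, each monomial of degree $<N$ is a $K$-linear combination of the $b_i$. Clearing denominators, we find $0\ne c_1\in R$ with
$$c_1A\subset\sum_iRb_i+\sum_jAu_j.$$
Iterating this inclusion gives, for each $\psi\in A$, an $(x)$-adically convergent expansion
$$c_1\psi=\sum_ib_i\,\psi_i(u/c_1),\qquad\psi_i\in R[[y]].$$

Apply this to $\psi=g(u)$. The ring $L[[x]]$ is finite over $L[[u]]$, and both rings are regular of dimension $m$. So $L[[x]]$ is free over $L[[u]]$, with basis $(b_i)$. It follows that $c_1g(y)=\psi_1(y/c_1)$. Since $\psi_1(0)=0$, we obtain $g(c_1^2y)\in R[[y]]$. ∎

**Lemma 3.2.** *Let $\varphi:G\to H$ be a homomorphism over $R$, and let $I\subset H_L$ be its image. There exist an integer $e$, a formal group $E$ over $K$, a homomorphism $\theta:H_K\to E$, and morphisms $s:H_K\to G_K$ and $\iota:E\to H_K$, with the following properties.*

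1. *$\varphi\circ s=[p^e]$ on $I$. In particular, $\varphi\circ s\circ\varphi=[p^e]\circ\varphi$.*
2. *$\theta\circ\varphi=0$, $\theta\circ\iota=[p]$, and $[p]$ maps $\ker\theta_L$ into $I$.*
3. *For sufficiently divisible $t$, all of $E^{[t]},\theta^{[t]},s^{[t]},\iota^{[t]}$ are defined over $R$.*

*Proof.* Let $Z$ be the reduced kernel of $\varphi_L$, and put $m=\dim I$. Choose a coordinate subspace $S\subset G$ whose tangent space is complementary to $\operatorname{Lie}Z$. Call its coordinates $x_1,\dots,x_m$. Then $S_L\to G_L/Z$ is an isomorphism of formal schemes.

Number the coordinates of $H$ so that $y_1,\dots,y_m$ restrict to coordinates on $I$. Put $u=(\varphi_1,\dots,\varphi_m)|_S$. A power of Frobenius kills the kernel of $G_L/Z\to I$. So for some $a$,
$$L[[x_1^{p^a},\dots,x_m^{p^a}]]\subset L[[u]]\subset L[[x]].$$
The components of $[p^a]_G|_S$ and of $\varphi|_S$ thus lie in $L[[u]]\cap R[[x]]$. By Lemma 3.1,
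$$[p^a]_G|_S=s_0(u),\qquad\varphi|_S=w(u),$$
with $s_0$ and $w$ moderate.

Regard $s_0$ as a morphism on $H_K$ through the first $m$ coordinates. Then $\varphi s_0\varphi|_S=[p^a]\varphi|_S$, so $\varphi s_0=[p^a]$ on $I$. Put $s=s_0\circ[p]$ and $e=a+1$. This proves (1).

The morphism $w$ parametrizes $I$. Let $\iota:E\to H_K$ be the inclusion of the coordinate subspace $y_1=\dots=y_m=0$. The morphism
$$(y,z)\longmapsto w(y)+_H\iota(z)$$
is moderate and has invertible Jacobian. The second component $\theta_0$ of its inverse is therefore moderate, and it identifies $H_L/I$ with $E_L$.

The resulting group law $\theta_0(\iota z+_H\iota z')$ on $E$ is moderate, with linear part $z+z'$. Put $\theta=\theta_0\circ[p]$. This proves (2). The moderate morphisms $s$ and $\theta$ have no linear terms, so (3) follows. ∎

**Proposition 3.3.** *For sufficiently divisible $t$, the homomorphism $\theta$ induces an isogeny of $W_n(R)$-modules*
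$$\operatorname{coker}\bigl(M_n(G;tR)\to M_n(H;tR)\bigr)\longrightarrow M_n(E^{[t]}).$$

*Proof.* Apply $(-)^{[t]}$ to all the data, and drop it from the notation. For $\delta\in M(E)$ we have $\theta(\varepsilon(\iota\delta))=p\delta$. So $p$ kills the cokernel of the displayed map.

Suppose that $\gamma\in M(H)$ satisfies $\theta\gamma=V^n\delta$. Then $\theta$ kills $\gamma_1=p\gamma-V^n\varepsilon(\iota\delta)$. Hence $p\gamma_1$ is a curve in $I$, and
$$p^{e+1}\gamma_1=\varphi\bigl(\varepsilon(s(p\gamma_1))\bigr).$$
So $p^{e+2}$ kills the kernel. ∎

### 3.2. From fibres to families

**Proposition 3.4.** *Let $R$ be of finite type over $k$, and let $G'\xrightarrow{\alpha}G\xrightarrow{\beta}G''$ be a complex of formal groups over $R$. Write $\mathsf H_n(J)$ for the middle homology after applying $M_n(-;J)$. Fix an ideal $J\subset R$.*

*(a) A power of $p$ kills the cokernel of $\mathsf H_\infty(R)\to\mathsf H_\infty(R/J)$.*

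*(b) Suppose that $\mathsf H_\infty(\kappa(x))\otimes\mathbb Q=0$ for every closed point $x$. Then the family $\mathsf H_n(J[1/f])$, indexed by $n\le\infty$ and $f\in R$, is negligible.*

*Proof.* For each prime $\mathfrak p$, choose $c_{\mathfrak p}\notin\mathfrak p$ such that Lemma 3.2(3) holds over $R/\mathfrak p$, for both $\alpha$ and $\beta$ and for all nonzero multiples of $c_{\mathfrak p}$.

We claim that there is a chain of ideals $0=J_0\subset\dots\subset J_r=J$ in which each $J_l/J_{l-1}$ is of one of two kinds:

- it has square zero; or
- for some prime $\mathfrak p\supset J_{l-1}$, reduction maps it isomorphically onto $t(R/\mathfrak p)$, where $t$ is a nonzero multiple of $c_{\mathfrak p}$.

Indeed, if $J_{l-1}\ne J$, choose $a\in J/J_{l-1}$ whose annihilator is a prime $\mathfrak p$. If $a\in\mathfrak p/J_{l-1}$, then $a^2=0$, and we adjoin $a$. Otherwise we adjoin $c_{\mathfrak p}a$. The process stops because $R$ is Noetherian.

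**(a)** Let $\delta\in M(G'';J_l)\cap\beta M(G)$. We claim that there are $e$ and $\gamma_1\in M(G;J_l)$ with
$$p^e\delta-\beta\gamma_1\in M(G'';J_{l-1})\cap\beta M(G).$$
For a step of the first kind, take $e=1$ and $\gamma_1=0$. For a step of the second kind, Lemma 3.2 gives $p^e\bar\delta=\beta(\varepsilon(s\bar\delta))$ over $R/\mathfrak p$. The curve $\varepsilon(s\bar\delta)$ has coefficients in $t(R/\mathfrak p)$, so it lifts to the required $\gamma_1$.

Descending the chain gives an integer $N$ with
$$p^N\bigl(M(G'';J)\cap\beta M(G)\bigr)\subset\beta M(G;J).$$
Lift a cycle $\bar\gamma$ over $R/J$ to $\gamma\in M(G)$. Then $p^N\beta\gamma=\beta\gamma'$ for some $\gamma'\in M(G;J)$. The cycle $p^N\gamma-\gamma'$ lifts $p^N\bar\gamma$.

**(b)** By exactness in $J$, it suffices to treat each step of the chain, localized at $f$. Steps of the first kind are killed by $p$. So we may assume that $R$ is a domain, that $f\ne0$, and that $J=tR$ with $t$ as above.

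Take $s_\alpha$ and $s_\beta$ from Lemma 3.2. After precomposing with powers of $[p]$, they have the same exponent $e$. They are defined over $R[1/t]$, and they preserve curves with coefficients in $tR[1/f]$. Put
$$g=\dim G,\qquad\rho=[p^e]-_G(s_\beta\circ\beta).$$
Then $\beta\circ\rho=0$. We claim that
$$\alpha\circ s_\alpha\circ[p^g]\circ\rho=[p^{e+g}]\circ\rho.\tag{1}$$

It suffices to check (1) at each closed point $x$ of $\operatorname{Spec}R[1/t]$. Let $Z$ be the reduced kernel of $\beta_x$, and let $I$ be the image of $\alpha_x$. The surjection $M(Z)\to M(Z/I)$ kills $\alpha M(G'_x)$. So $M(Z/I)$ is torsion, by hypothesis. It is finitely generated over the Cartier ring, and hence a power of $p$ kills $Z/I$.

The images of $[p^j]$ on $Z/I$ form a decreasing chain of smooth subgroups. This chain is stationary as soon as the dimension fails to drop. Hence $[p^g]Z\subset I$.

The morphism $\rho_x$ factors through $Z$, because its source is reduced. Thus $[p^g]\rho_x$ factors through $I$. Specializing $\alpha s_\alpha\alpha=[p^e]\alpha$ at $x$ shows that $\alpha s_\alpha=[p^e]$ on $I$. This proves (1).

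Now let $\gamma\in M(G;tR[1/f])$ satisfy $\beta\gamma=V^n\delta$, where $\delta\in M(G'';tR[1/f])$. If $n=\infty$, take $\delta=0$. For finite $n$ we have $\delta(T^{p^n})=\beta(\gamma(T))$. In both cases $\beta(s_\beta\delta)=p^e\delta$. Therefore
$$\gamma_1=p^e\gamma-V^n\varepsilon(s_\beta\delta)$$
satisfies $\beta\gamma_1=0$, and so $\rho\gamma_1=p^e\gamma_1$. Evaluate (1) on $\gamma_1$ and apply $\varepsilon$:
$$p^{2e+g}\gamma_1=\alpha\bigl(\varepsilon(s_\alpha(p^{e+g}\gamma_1))\bigr)\in\alpha M(G';tR[1/f]).$$
Thus $p^{3e+g}$ kills $\mathsf H_n(tR[1/f])$ for all $n$ and $f$. ∎

## 4. The fibre criterion

We combine the formal groups of hypersurfaces [AM, St] with a Mayer–Vietoris argument like that of [BBE, §2].

**Lemma 4.1.** *Let $J,I_1,\dots,I_b$ be ideals in an $\mathbb F_p$-algebra. For nonempty $S\subset\{1,\dots,b\}$, put $I_S=\prod_{i\in S}I_i$. Let $C(J;I_1,\dots,I_b)$ be the complex with $W_n(JI_S)$ in degree $1-|S|$, whose differentials are alternating sums of inclusions. Then the augmentation*
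$$C(J;I_1,\dots,I_b)\to W_n(JI_1+\dots+JI_b)$$
*is an isogeny, with a bound that depends only on $b$. This includes $n=\infty$.*

*Proof.* The case $b=1$ is trivial. In general, the complex is the cone of
$$C(JI_b;I_1,\dots,I_{b-1})\to C(J;I_1,\dots,I_{b-1})\oplus W_n(JI_b).$$
Put $\mathfrak a=J(I_1+\dots+I_{b-1})$ and $\mathfrak b=JI_b$. By induction, we may replace this cone by
$$W_n(\mathfrak aI_b)\to W_n(\mathfrak a)\oplus W_n(\mathfrak b).$$
We have $(\mathfrak a\cap\mathfrak b)^2\subset\mathfrak aI_b\subset\mathfrak a\cap\mathfrak b$. So $p=VF$ kills $W_n(\mathfrak a\cap\mathfrak b)/W_n(\mathfrak aI_b)$. The lemma now follows from the exact sequence
$$0\to W_n(\mathfrak a\cap\mathfrak b)\to W_n(\mathfrak a)\oplus W_n(\mathfrak b)\to W_n(\mathfrak a+\mathfrak b)\to0.\qquad∎$$

**Proposition 4.2.** *Let $R$ be of finite type over $k$, let $\overline Y$ be projective over $R$, and let $\mathcal I\subset\mathcal O_{\overline Y}$ be a coherent ideal. There is a bounded complex $G^\bullet$ of formal groups over $R$, together with morphisms*
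$$M_n(G^\bullet;R')\to R\Gamma\bigl(\overline Y_{R'},W_n(\mathcal I\mathcal O_{\overline Y_{R'}})\bigr)$$
*in $D(W_nR')$ that are natural in the $R$-algebra $R'$. They form an isogeny, uniformly in $R'$ and in $n\le\infty$.*

*Proof.* Embed $\overline Y$ in the hyperplane $x_N=0$ of $\mathbb P^N_R$, with $N\ge1$. Choose forms $f_1,\dots,f_b$ of positive degree such that $f_1,\dots,f_a$ define $\overline Y$ and all $b$ forms define $V(\mathcal I)$.

We can make every $f_i$ monic in $x_N$. Take $f_1=x_N$, choose the others free of $x_N$, and then add $x_N^{\deg f_i}$ to each of them. Put $I_i=(f_i)\subset\mathcal O_{\mathbb P^N}$. After any base change, $I_S\cong\mathcal O(-d_S)$, where $d_S=\sum_{i\in S}\deg f_i>0$.

The cohomology of $\mathcal O(-d_S)$ is concentrated in degree $N$, is finite free, and commutes with base change. By the $V$-filtration, $W_nI_S$ also has cohomology only in degree $N$. The transition maps in $n$ are surjective, so the same holds for $n=\infty$.

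It follows that $M_S=H^N(\mathbb P^N_R,WI_S)$ is a $V$-complete Cartier module with $V$ injective, and that
$$M_S/V^nM_S=H^N(\mathbb P^N_R,W_nI_S).$$
By Cartier theory, $M_S=M(G_S)$ for a formal group $G_S$. This construction commutes with base change, since it does so modulo $V$.

Put $G^j=\bigoplus G_S$, where the sum is over the sets $S\not\subset\{1,\dots,a\}$ with $|S|=N+1-j$. The signed inclusions of ideals make $G^\bullet$ a complex. By construction, $M_n(G^\bullet;R')$ computes the hypercohomology on $\mathbb P^N_{R'}$ of
$$C(\mathcal O;I_1,\dots,I_b)/C(\mathcal O;I_1,\dots,I_a).$$
This quotient maps to $W_n(\mathcal I\mathcal O_{\overline Y_{R'}})$. Compute cohomology with the standard affine cover, and apply Lemma 4.1 on each intersection of its members. ∎

**Proof of Theorem D.** We may assume that $X=\operatorname{Spec}R$. Take $G^\bullet$ from Proposition 4.2, and apply Proposition 3.4 to $G^{i-1}\to G^i\to G^{i+1}$. By (Q1), condition (1) is exactly the hypothesis of Proposition 3.4(b).

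If (1) holds, the groups $H^i(f^{-1}U,W_n\mathcal I)$ are therefore negligible, uniformly in $n\le\infty$ and in the principal open subsets $U\subset X$. Sheafifying gives (2). Clearly (2) implies (3).

Assume (3), and take a class in $H^i(\overline Y_x,W(\mathcal I\mathcal O_{\overline Y_x}))$. By Proposition 3.4(a), a $p$-power multiple of it lifts to $H^i(\overline Y,W\mathcal I)$. The lift becomes torsion over a neighbourhood of $x$. So the original class is torsion, and (1) follows from (Q1). ∎

## 5. From global to local vanishing

**Theorem 5.1.** *Let $\pi:Y\to X$ be a projective surjective morphism of varieties, with $Y$ smooth and $\dim X=m$. The groups*
$$H^i_{\pi^{-1}(x)}(Y,W_n\mathcal O_Y),\qquad i<m,\quad n<\infty,\quad x\in X\text{ closed},$$
*form a negligible family.*

*Proof.* We may assume that $X$ is affine. By Noether normalization we may then assume that $X=\mathbb A^m$, since each original group is a direct summand of a new one.

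**Step 1: vanishing on fibres.** Let $U\subset\mathbb A^m$ be a nonempty affine open subset. Embed it as a closed subvariety of an affine space, and let $\overline U$ be its projective closure. Choose a projective compactification of $\pi^{-1}U$ that maps to $\overline U$, and a smooth projective alteration $P$ of this compactification.

The pullback $D$ of the hyperplane at infinity is semiample, with $\kappa(P,D)=m$. The map $P\setminus D\to\pi^{-1}U$ is an alteration of smooth varieties. By Poincaré duality, pullback along it is injective on compactly supported rigid cohomology. So (Q1) and (Q3) give
$$H^i_c(\pi^{-1}U)^{<1}=0\qquad(i<m).$$

The open–closed exact sequence and induction on $r$ now show that, for any polynomials $g,g_1,\dots,g_r$,
$$H^i_c\bigl(\pi^{-1}\{g_1=\dots=g_r=0,\ g\ne0\}\bigr)^{<1}=0\qquad(i<m-r).$$
A closed point of $\mathbb A^r$ is cut out by $r$ equations. Hence, for any morphism $\mathbb A^m\to\mathbb A^r$, the closed fibres of the composite $Y\to\mathbb A^r$ satisfy
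$$H^i_c(Y_x)^{<1}=0\qquad(i<m-r).\tag{2}$$

We will construct open immersions of varieties
$$Y=Y_m\subset Y_{m-1}\subset\dots\subset Y_0$$
and projective morphisms $f_r:Y_r\to\mathbb A^r$ whose restrictions to $Y$ factor through $\pi$. Let $\mathcal I_r$ be the radical ideal of $Y_r\setminus Y$, and put
$$L^i_r(n,x)=H^i_{f_r^{-1}(x)}(Y_r,W_n\mathcal I_r).$$
Start with $f_m=\pi$. Suppose that $f_r$ has been constructed and that $r\ge1$.

**Step 2: one hypersurface detects all the local classes.** Put $R=\mathcal O(\mathbb A^r)$ and $j=m-r$. Take $G^\bullet$ from Proposition 4.2 for $(Y_r,\mathcal I_r)$. Choose $t\ne0$ as in Proposition 3.3 for $G^{j-1}\to G^j$. Put $C_n=M_n(G^\bullet;tR)$.

By (2) and Proposition 3.4(b), $C_n$ has negligible cohomology in degrees $<j$. So it maps by an isogeny to the complex
$$\operatorname{coker}(C_n^{j-1}\to C_n^j)\to C_n^{j+1}\to\cdots,$$
which starts in degree $j$.

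Each term of this complex is isogenous, as a $W_nR$-module, to $M_n$ of a formal group over $R$. For the first term this is Proposition 3.3. Such a module is filtered by Frobenius pushforwards of free $R$-modules. Its local cohomology at any closed point is therefore concentrated in degree $r$. Hence $H^i_x(C_n)$ is negligible for $i<j+r=m$, uniformly in $n$ and $x$.

Let $B=f_r^{-1}(V(t))$. Consider the exact sequence
$$0\to C_n\to M_n(G^\bullet;R)\to M_n(G^\bullet;R/t)\to0.$$
Together with Proposition 4.2, it shows that the restriction maps
$$L^i_r(n,x)\to H^i_{B_x}\bigl(B,W_n(\mathcal I_r\mathcal O_B)\bigr)\tag{3}$$
have negligible kernels for $i<m$.

**Step 3: enlarging supports.** We use a projection that is finite on $V(t)$, a device familiar from [No]. After an automorphism of $\mathbb A^r=\mathbb A^{r-1}\times\mathbb A^1$, the scheme $V(t)$ is finite over $\mathbb A^{r-1}$.

Embed $Y_r$ in $\mathbb P^N\times\mathbb A^r$. Let $Y_{r-1}$ be its closure in $\mathbb P^N\times\mathbb A^{r-1}\times\mathbb P^1$, and let $f_{r-1}$ be the projection to $\mathbb A^{r-1}$. If $y$ is the image of $x$, excision and enlargement of supports give a map
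$$L^i_r(n,x)\to L^i_{r-1}(n,y).\tag{4}$$

The scheme $B$ is proper over $\mathbb A^{r-1}$, so it is closed in $Y_{r-1}$. As a set, its fibre $B_y$ is the disjoint union of the finitely many nonempty $B_{x'}$ with $x'\mapsto y$. Consequently (3) factors through (4): restrict to $B$, and then project to the summand supported on $B_x$. So (4) has negligible kernel for $i<m$.

**Step 4: conclusion.** Composing the $m$ maps (4) gives the local-to-global map
$$H^i_{\pi^{-1}(x)}(Y,W_n\mathcal O_Y)\to H^i(Y_0,W_n\mathcal I_0).$$
For $i<m$ its kernel is negligible. Its target is negligible by (2) with $r=0$ and by Theorem D over $\operatorname{Spec}k$. ∎

**Proof of Theorem B.** For projective $\pi$, this follows from Theorem 5.1 and (Q4).

In general, assume that $X$ is affine. Choose a generically étale alteration $\nu:Y'\to Y$ with $Y'$ smooth and quasi-projective. Then $Y'$ is projective over $X$. Pullback and trace give maps
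$$W_n\omega_Y\to R\nu_*W_n\omega_{Y'}\to W_n\omega_Y.$$
The composite is $\deg\nu$ over the open set where $\nu$ is finite étale. It is therefore $\deg\nu$ everywhere, because $W_n\omega_Y$ has no nonzero section with nowhere dense support. The projective case, applied to $\pi\nu$, finishes the proof. ∎

## 6. Singularities

**Lemma 6.1.** *Let $\pi:Y\to X$ be a quasi-resolution, and put $d=\dim X$.*

*(a) For $U\subset X$ affine open, $Z\subset U$ closed, $n\le\infty$ and $i<\operatorname{codim}Z$, the groups $H^i_Z(U,R\pi_*W_n\mathcal O_Y)$ form a negligible family.*

*(b) For $j\ge1$ and $n\le\infty$, the sheaf $R^j\pi_*W_n\mathcal O_Y$ vanishes outside a closed subset of codimension at least $j+1$.*

*(c) Condition (W2) holds.*

*Proof.* Choose a finite surjection $\nu:Y'\to Y$ from a smooth variety.

**(a)** Let $\Gamma$ be the automorphism group of a normal hull of $k(Y')/k(Y)$. Let $p^a$ be the degree of its fixed field over $k(Y)$; this extension is purely inseparable. Since $Y$ is normal, $V^aF^a\sum_{\gamma\in\Gamma}\gamma$ defines a map $\nu_*W_n\mathcal O_{Y'}\to W_n\mathcal O_Y$. Its restriction to $W_n\mathcal O_Y$ is multiplication by $p^a|\Gamma|$. So we may replace $Y$ by $Y'$.

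For finite $n$, (Q4) shows that the groups in question are the cohomology of
$$R\operatorname{Hom}\bigl(R\Gamma(Y'_U,W_n\omega_{Y'})[d],\ R\Gamma_Z(U,\omega_n^\bullet)\bigr).$$
By Theorem B, the first argument is isogenous to a module placed in degree $-d$. Representing $\omega_n^\bullet$ by its residual complex shows that the second argument lies in degrees $\ge-\dim Z$. So the cohomology is negligible in degrees $<d-\dim Z$. The case $n=\infty$ follows from the Milnor sequence.

**(b)** The locus where the fibres have dimension at least $j$ is closed, of codimension at least $j+1$. Over an affine open subset of its complement, $H^j(W_n\mathcal O)=0$ for all finite $n$, and the transition maps on $H^{j-1}(W_n\mathcal O)$ are surjective. The Milnor sequence gives the case $n=\infty$.

**(c)** Up to bounded torsion, $W\omega_Y$ is a direct summand of $\nu_*W\omega_{Y'}$ [CR, §4]. By Theorem B and the Milnor sequence, it suffices to show that the tower $A_n=H^0(Y'_U,W_n\omega_{Y'})$ is Mittag-Leffler for every affine open $U\subset X$.

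We use the following facts from [Ba, §§2.1–2.2], which extend [BB]. Each $A_n$ is a coherent $W_n\mathcal O(U)$-module with a Cartier operator $C$. The transition maps commute with $C$ and equal $C\circ F$. In any coherent module with a Cartier operator, the images of the powers of $C$ stabilize, and descending chains of $C$-stable submodules stabilize up to $C$-nilpotence.

Put $N_l=\operatorname{im}(A_{n+l}\to A_n)$. These submodules are $C$-stable, and $N_{l+1}\subset CN_l$. Choose $l_0$ such that $N_{l_0}/N_l$ is $C$-nilpotent for all $l\ge l_0$. The stable image of $C$ on $N_{l_0}$ is then contained in every $N_l$. For large $l$ it also contains $N_l$, since $N_l\subset C^{l-l_0}N_{l_0}$. So the $N_l$ stabilize. ∎

### Proof of Theorem A

The deduction from Witt–GR vanishing follows the pattern of [Sm] and [Ba]. Let $\pi:Y\to X$ be a quasi-resolution. For finite $n$, put
$$\mathcal K_n=R\pi_*W_n\mathcal O_Y,\qquad\mathcal C_n=\operatorname{cone}(W_n\mathcal O_X\to\mathcal K_n).$$
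For a closed point $x$, let $N_n$ be the kernel of $H^d_x(W_n\mathcal O_X)\to H^d_x(\mathcal K_n)$. We first show that
$$p^{h-1}N_n=0.\tag{5}$$

Let $T_n\subset H^d_x(W_n\mathcal O_X)$ consist of the classes $\xi$ for which some $c\ne0$ satisfies $[c]F^a\xi=0$ for all $a\ge0$.

The module $N_n$ is $F$-stable. It is a quotient of $H^{d-1}_x(\mathcal C_n)$, which is the Matlis dual of $\mathcal H^{1-d}(\mathbb D\mathcal C_n)_x$. The latter module vanishes at the generic point, because there $\mathcal C_n$ is concentrated in degree $0$. So some $[c]\ne0$ kills $N_n$. Hence $N_n\subset T_n$.

Since $X$ is Cohen–Macaulay, $H^i_x(W_n\mathcal O_X)=0$ for $i<d$, and the sequence
$$0\to H^d_x(W_{n-1}\mathcal O_X)\xrightarrow{V}H^d_x(W_n\mathcal O_X)\to H^d_x(\mathcal O_X)\to0$$
is exact. Let $n\ge h$ and $\xi\in T_n$. Applying $(*_h)$ to the restriction of $\xi$ shows that $\xi=V\xi'$. Since
$$[c]F^aV\xi'=V([c^p]F^a\xi')$$
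and $V$ is injective, we have $\xi'\in T_{n-1}$. Iterating gives
$$T_n\subset V^{n-h+1}H^d_x(W_{h-1}\mathcal O_X),$$
where $W_0=0$. This proves (5) for $n\ge h$. For $n<h$ it is trivial.

By (5), the Cohen–Macaulay property and Lemma 6.1(a), the groups $H^i_x(\mathcal C_n)$ are negligible for $i<d$, uniformly in $n$ and $x$.

Now let $i\ge d$. Since $X$ is normal, $(\pi_*\mathcal O_Y)^{p^a}\subset\mathcal O_X$ for some $a$. So $p^a=V^aF^a$ kills $\mathcal H^0(\mathcal C_n)$. For $j\ge1$, the support of $\mathcal H^j(\mathcal C_n)$ has dimension at most $d-j-1$, by Lemma 6.1(b). These sheaves do not contribute to $H^i_x(\mathcal C_n)$. So this group is negligible for $i\ge d$ as well.

By local duality, $\mathbb D\mathcal C_n$ has negligible cohomology. By biduality, so does $\mathcal C_n$. Taking the derived inverse limit over $n$ gives (W1). Condition (W2) is Lemma 6.1(c). ∎

### Proof of Theorem C

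The implication (1)⇒(2) is proved in [CR].

**(2)⇒(3), for every quasi-resolution.** This step is a Witt analogue of Kovács's splitting criterion [Ko]. Let $g:Y_1\to X$ give the splitting, and let $\pi:Y\to X$ be a quasi-resolution. Put $\mathcal K=R\pi_*W\mathcal O_Y\otimes\mathbb Q$.

A quasi-resolution of the reduced dominant component of $Y\times_XY_1$ is also a quasi-resolution of $Y_1$. By (Q2), the split map $W\mathcal O_X\otimes\mathbb Q\to Rg_*W\mathcal O_{Y_1}\otimes\mathbb Q$ therefore factors through $\mathcal K$. Hence
$$\mathcal K\cong(W\mathcal O_X\otimes\mathbb Q)\oplus\mathcal C$$
for some complex $\mathcal C$. This complex vanishes on the dense open set where $X$ is normal and $\pi$ is finite.

Suppose that $\mathcal C\ne0$. Let $Z$ be the closure of its support, and put $c=\operatorname{codim}Z\ge1$. Then $\mathcal C=R\underline\Gamma_Z\mathcal C$ is a direct summand of $R\underline\Gamma_Z\mathcal K$. On a Noetherian space, cohomology with supports commutes with $\otimes\mathbb Q$. So Lemma 6.1(a) gives $\mathcal H^j(\mathcal C)=0$ for $j<c$.

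For $j\ge c$, Lemma 6.1(b) shows that $\mathcal H^j(\mathcal C)$ vanishes outside a closed set of codimension at least $c+1$. This contradicts the definition of $c$. Hence $\mathcal C=0$.

Theorem D now gives $H^i_c(Y_x)^{<1}=0$ for $i>0$. Let $X_1=\operatorname{Spec}_X\pi_*\mathcal O_Y$. Since $\mathcal H^0(\mathcal C)=0$, the map
$$W(\kappa(x))\otimes\mathbb Q\to\prod_{x'\in X_1,\ x'\mapsto x}W(\kappa(x'))\otimes\mathbb Q$$
is surjective. So there is exactly one such point $x'$, and $\kappa(x')=\kappa(x)$. By Stein factorization, $Y_x$ is geometrically connected.

**(3), for one quasi-resolution, implies (1).** By Theorem D, a power of $p$ kills $R^i\pi_*W\mathcal O_Y$ for $i>0$. The finite map $X_1\to X$ is bijective on $\bar k$-points, so it is a universal homeomorphism. Hence $\mathcal O_{X_1}^{p^a}\subset\mathcal O_X$ for some $a$, and $p^a$ kills $\pi_*W\mathcal O_Y/W\mathcal O_X$.

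Thus (W1) holds for $\pi$, and by (Q2) it holds for every quasi-resolution. Condition (W2) is Lemma 6.1(c). ∎

### Proof of Corollary E

By Chow's lemma and (Q2), there is a morphism $Y\to X'$ such that $Y$ is a quasi-resolution of both $X'$ and $X$. Consider a fibre of $Y$ over an $\mathbb F_q$-point of either variety. By Theorem C, the part of slope $<1$ of its rigid cohomology is that of a point. By the trace formula [ELS], its number of $\mathbb F_q$-points is congruent to $1$ modulo $q$. Therefore
$$1\equiv\#Y_x(\mathbb F_q)=\sum_{x'\in X'_x(\mathbb F_q)}\#Y_{x'}(\mathbb F_q)\equiv\#X'_x(\mathbb F_q)\pmod q.\qquad∎$$

## References

- [AM] M. Artin, B. Mazur, *Formal groups arising from algebraic varieties*, Ann. Sci. École Norm. Sup. 10 (1977).
- [Ba] J. Baudin, *A Grauert–Riemenschneider vanishing theorem for Witt canonical sheaves*, arXiv:2506.14647.
- [BKR] J. Baudin, T. Kawakami, L. Rösler, *On Grauert–Riemenschneider vanishing for Cohen–Macaulay schemes of klt type*, arXiv:2506.21381.
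- [BBE] P. Berthelot, S. Bloch, H. Esnault, *On Witt vector cohomology for singular varieties*, Compos. Math. 143 (2007).
- [BB] M. Blickle, G. Böckle, *Cartier modules: finiteness results*, J. Reine Angew. Math. 661 (2011).
- [BE] M. Blickle, H. Esnault, *Rational singularities and rational points*, arXiv:math/0601131.
- [CR] A. Chatzistamatiou, K. Rülling, *Hodge–Witt cohomology and Witt-rational singularities*, Doc. Math. 17 (2012), 663–781.
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [De] M. Demazure, *Lectures on p-divisible groups*, Lecture Notes in Math. 302, Springer, 1972.
- [Ek] T. Ekedahl, *On the multiplicative properties of the de Rham–Witt complex I*, Ark. Mat. 22 (1984).
- [ELS] J.-Y. Étesse, B. Le Stum, *Fonctions L associées aux F-isocristaux surconvergents I*, Math. Ann. 296 (1993).
- [K+] T. Kawakami, T. Takamatsu, H. Tanaka, J. Witaszek, F. Yobuko, S. Yoshikawa, *Quasi-F-splittings in birational geometry III*, arXiv:2408.01921.
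- [Ko] S. Kovács, *A characterization of rational singularities*, Duke Math. J. 102 (2000).
- [Ma] Y. Matsumoto, *Inseparable maps on $W_n$-valued local cohomology groups of non-taut rational double point singularities and the height of K3 surfaces*, arXiv preprint, July 2019; version of March 2022.
- [No] M. Nori, *Constructible sheaves*, in Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Institute, 2002.
- [Sm] K. Smith, *F-rational rings have rational singularities*, Amer. J. Math. 119 (1997).
- [St] J. Stienstra, *Formal group laws arising from algebraic varieties*, Amer. J. Math. 109 (1987).
- [Zi] T. Zink, *Cartiertheorie kommutativer formaler Gruppen*, Teubner, 1984.
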